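\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cW{{\mathcal W}}
\def\gen{{\mathtt g}}
\def\Id{\mathrm{Id}}

\begin{document}
\title[Transparent connections and bundles on $M\times M$]{Transparent connections and vector bundles on the square of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the unitary connections and Higgs fields, of any rank $n$, that have trivial transport around every closed geodesic of a closed oriented Anosov surface $M$. Modulo gauge they correspond bijectively to algebraic vector bundles on $M\times M$ that are trivial off the diagonal, together with an inner product on the sections there. Connections alone correspond to bundles on the symmetric square. It follows that the moduli space depends only on the conformal class of the metric. It is a disjoint union of quotients of quasi-projective varieties by $U(n)$, and we find the dimensions of these varieties up to a bounded error.
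\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected oriented surface of genus $\gen\geq 2$. A {\it pair} of rank $n$ consists of a unitary connection $\nabla$ and a skew-Hermitian endomorphism $\Phi$, the Higgs field, on a Hermitian vector bundle $E\to M$ of rank $n$. The pair is {\it transparent} if, along every closed geodesic $\gamma$, all solutions of $\nabla_{\dot\gamma}\xi+\Phi\xi=0$ close up after one turn. When $\Phi=0$ we speak of a transparent connection. This paper determines all transparent pairs when the geodesic flow of $g$ is Anosov.

The problem was first studied in this setting by G.P. Paternain \cite{P1}. His classification theorem \cite[Theorem B]{P1} identifies the transparent connections modulo gauge with the solutions $f:SM\to\mathfrak u(n)$ of
\begin{equation}
H(f)+VX(f)=[X(f),f]
\label{eq:pde}
\end{equation}
that satisfy a cohomological constraint, modulo $U(n)$. Here $\{X,H,V\}$ is the usual frame of the unit circle bundle $SM$. For $SU(2)$ he also found the solutions that do not depend on the velocity. He later proved that, in negative curvature, B\"acklund transformations generate all transparent $SU(2)$-connections \cite{P2} and all transparent $SO(3)$-pairs \cite{P3}. That description is recursive: each step needs a holomorphic subbundle for the connection produced at the step before, and this connection depends on the metric. Related results in all dimensions are the finite degree theorem in negative curvature of C. Guillarmou, Paternain, M. Salo and G. Uhlmann \cite{GPSU}, and the work of M. Ceki\'c and T. Lefeuvre on the holonomy inverse problem \cite{CL}.

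For the round sphere there is an answer of a different kind. As reported in \cite{P1}, L. Mason described the transparent connections by holomorphic bundles on the projective plane with a Hermitian metric along a real slice (see \cite{Ma} for the method). The projective plane is the symmetric square of the sphere. We shall see that an answer of this kind holds for every Anosov surface, although the metric has no continuous symmetry and need not be real analytic.

Regard $M$ as a complex projective curve and let $\Delta\subset M^2=M\times M$ be the diagonal. The regular functions on $M^2\setminus\Delta$ are constant.

\medskip

\noindent{\bf Theorem A}. {\it Suppose the geodesic flow of $g$ is Anosov. There is a 1-1 correspondence between the isomorphism classes of transparent pairs $(E,\nabla,\Phi)$ of rank $n$ and the isomorphism classes of couples $(\cF,h)$, where
\begin{enumerate}
\item $\cF$ is an algebraic vector bundle of rank $n$ on $M^2$ that is algebraically trivial on $M^2\setminus\Delta$;
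\item $h$ is a Hermitian inner product on the $n$-dimensional vector space $H^0(M^2\setminus\Delta,\cF)$.
\end{enumerate}
The holomorphic bundle $(E,\nabla^{0,1})$ is isomorphic to $\cF|_\Delta$.}

\medskip

Let $\tau(x,y)=(y,x)$ and let $\varpi:M^2\to \mathrm{Sym}^2M$ be the quotient by $\tau$.

\medskip

\noindent{\bf Theorem B}. {\it Under the same hypothesis, the isomorphism classes of transparent connections of rank $n$ are in 1-1 correspondence with those of couples $(\cG,h)$, where $\cG$ is an algebraic vector bundle of rank $n$ on $\mathrm{Sym}^2M$ with $\varpi^*\cG$ trivial on $M^2\setminus\Delta$, and $h$ is a $\tau$-invariant inner product on $H^0(M^2\setminus\Delta,\varpi^*\cG)$. The couple given by Theorem A is $(\varpi^*\cG,h)$.}

\medskip

Thus the non-linear equation (\ref{eq:pde}) is replaced by algebraic data that involve only the complex structure of $M$. These data also describe the moduli space. Let $\cL_n$ be the set of locally free sheaves $\cF$ with
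\begin{equation}
\cO(-N\Delta)^n\subset\cF\subset\cO(N\Delta)^n
\label{eq:sandwich}
\end{equation}
for some $N$, where $\cO=\cO_{M^2}$. We regard them as subsheaves of $\cO(*\Delta)^n=\bigcup_N\cO(N\Delta)^n$, so that $GL(n,\C)$ acts on $\cL_n$. Let $\cL(n,m,k)\subset\cL_n$ be the subset on which
\[\det\cF=\cO(-m\Delta),\qquad c_2(\cF)-\tfrac12c_1(\cF)^2=k.\]
We call the integer $k$ the {\it charge}. Varieties may be reducible or empty.

\medskip

\noindent{\bf Theorem C}. {\it The set $\cL(n,m,k)$ is a quasi-projective variety of complex dimension at most $nk-m^2(\gen-1)$. For fixed $n\geq2$ and $m$, its dimension is $nk+O(1)$ as $k\to\infty$. If $g$ is Anosov and $E$ has rank $n$ and degree $m(2\gen-2)$, then the space of transparent pairs on $E$ modulo gauge, with the $C^\infty$ topology, is homeomorphic to
\[\coprod_{k\geq0}\cL(n,m,k)/U(n).\]}

\medskip

Bundles of other degrees carry no transparent pairs. By Theorems B and C, {\it two conformal Anosov metrics have homeomorphic moduli spaces of transparent connections, and of transparent pairs}, and the homeomorphism preserves the holomorphic type of $E$. We also treat all compact connected structure groups and framed non-unitary pairs (Subsection \ref{sub:groups}), and we replace the pointwise curvature bound in \cite[Theorem A]{P1} by an integral one (Corollary \ref{cor:unique}).

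The proof has three steps. First, the solution given by the Livsic theorem has a finite Fourier expansion. In negative curvature this is in \cite{P1,P3,GPSU}, and Section \ref{sec:degree} supplies the Anosov case. Second, such a solution is encoded by a family of lattices in a space of Laurent series. This is the Grassmannian model of a loop group \cite{PS}, used as G. Segal used it for harmonic maps \cite{Se}. It is also a formal version of the twistor correspondence of J. Bohr and Paternain \cite{BP}; line bundles on the twistor space of an Anosov surface were classified by Bohr, Lefeuvre and Paternain \cite{BLP}. The third step is the main new one. We construct a formal change of variables that turns the geodesic vector field of {\it any} metric into the $\bar\partial$-operator of the formal neighbourhood of $\Delta$ in $M^2$. The construction goes order by order, in the manner of H. Grauert \cite{Gr}. It meets just one obstruction, which the Gauss--Bonnet theorem allows us to remove. This change of variables is not unique, and our correspondences depend on fixing one.

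The passage from bundles to transparent pairs works for every metric. The converse fails for some metrics (Remark \ref{rem:cap}). We do not know whether it holds for all metrics without conjugate points.

\section{Framings and Fourier modes}

Let $\pi:SM\to M$ be the unit circle bundle and $\phi_t$ the geodesic flow, with generator $X$. If $V$ generates the rotations of the fibres and $K$ is the Gaussian curvature, then
\[[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=KV.\]
Given a pair, we write $\nabla$ also for the pull-back connection on $\pi^*E$, and we set $P:=\nabla_X+\Phi$. A {\it framing} is a smooth unitary trivialization $w:\pi^*E\to SM\times\C^n$ with $X\circ w=w\circ P$. In a local unitary frame of $E$, where $\nabla=d+A$, it is a $U(n)$-valued function with
\begin{equation}
w^{-1}Xw=A+\Phi.
\label{eq:framing}
\end{equation}
Here and below 1-forms are regarded as functions on $SM$.

\begin{Lemma}
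A pair with a framing is transparent. If $g$ is Anosov, every transparent pair has a framing, which is unique up to left multiplication by a constant in $U(n)$.
\label{lem:livsic}
\end{Lemma}

\begin{proof}
The first claim is clear. For the second, $P$ generates a unitary cocycle with trivial periodic data. Since $E\oplus E^*$ is trivial, $\pi^*E$ is trivial by \cite[Proposition 2.4]{P1}. The cocycle is then a smooth coboundary by the smooth Livsic theorem \cite[Theorem 2.2]{P1}, and this gives $w$. Two framings differ by a flow invariant function, which is constant by transitivity.
\end{proof}

When $\Phi=0$, the associated solution of (\ref{eq:pde}) is $f=-V(w)w^{-1}$.

A section $u$ of $\pi^*E$ has a Fourier expansion $u=\sum_j u_j$, where $\Lambda u_j=ju_j$ and $\Lambda:=-i\nabla_V$. We say that $u$ has degree at most $N$ if $u_j=0$ for $|j|>N$. The Guillemin--Kazhdan operators $\eta_\pm=(\nabla_X\mp i\nabla_H)/2$ take mode $j$ to mode $j\pm1$ and are elliptic on each mode \cite{GK}. We write $\Omega_j$ for the smooth scalar functions of mode $j$. If $z$ is a holomorphic coordinate, we put
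\[g=\rho\,|dz|^2,\qquad \zeta:=dz(v),\qquad\mbox{so that}\quad\rho\,|\zeta|^2=1\ \mbox{on}\ SM.\]
The rule $a\,dz^j\mapsto a\zeta^j$ identifies the sections of $\kappa^j$ with $\Omega_j$, where $\kappa$ is the canonical bundle. Recall also that $\cO(-j\Delta)|_\Delta=\kappa^j$.

\section{Framings have finite degree}
\label{sec:degree}

In this section $g$ is Anosov.

\begin{Theorem}
For any pair there is $N$ such that every smooth solution of $Pu=0$ has degree at most $N$. The number $N$ depends only on $g$ and on upper bounds for $\Phi$, $\nabla\Phi$ and the curvature $F_\nabla$. In particular every framing has degree at most $N$.
\label{thm:degree}
\end{Theorem}

We follow the scheme of \cite{PSU12} for simple surfaces, in which an integrating factor makes the curvature of the bundle large. Here the integrating factor is only a distribution, and we need to control its growth.

\begin{Lemma}
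There is $\lambda$, depending only on $g$ and on bounds for $\Phi$ and $\nabla\Phi$, with the following property. Suppose $i\star F_\nabla\geq\lambda\,\Id$. If $u$ is smooth, $u_j=0$ for $j\leq0$ and $(Pu)_j=0$ for $j\geq2$, then $u=0$.
\label{lem:pestov}
\end{Lemma}

\begin{proof}
All norms are $L^2$-norms. Set $Q(\psi):=|P\psi|^2-\langle K\psi,\psi\rangle$. The stable and unstable bundles give two continuous solutions $r^\pm$ of $Xr+r^2+K=0$ that are nowhere equal (see \cite{PSU14}). Integration by parts gives $Q(\psi)=|P\psi-r^\pm\psi|^2$ for both signs. Hence, as in \cite{PSU14}, there is $\delta>0$ depending only on $g$ with
\[Q(\psi)\geq\delta\,(|P\psi|^2+|\psi|^2).\]

The operators $P$ and $\nabla_V$ are skew-adjoint, and $\nabla_VP=P\nabla_V+\nabla_H$. Therefore $|\nabla_VPu|^2-|P\nabla_Vu|^2=\langle[P\nabla_V,\nabla_H]u,u\rangle$. The structure equations give
\[[P\nabla_V,\nabla_H]=-P\nabla_X+(K\nabla_V+\star F_\nabla-\nabla_H\Phi)\nabla_V,\]
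and we obtain the Pestov identity
\[|\Lambda Pu|^2-|Pu|^2=Q(\Lambda u)+\langle i\star F_\nabla\Lambda u,u\rangle-\langle\Phi u,Pu\rangle-\langle i(\nabla_H\Phi)\Lambda u,u\rangle.\]
The left hand side is $\leq0$, since $Pu$ has only the modes $0$ and $1$. The curvature term is at least $\lambda|u|^2$. Next, $(Pu)_1=\Phi u_1+\eta_-u_2$ and $(P\Lambda u)_1=\Phi u_1+2\eta_-u_2$, so
\[2\langle\Phi u,Pu\rangle=\langle\Phi u_1,\Phi u_1+(P\Lambda u)_1\rangle.\]
Thus the last two terms of the identity are bounded by $C|u|(|u|+|P\Lambda u|+|\Lambda u|)$, and hence by $Q(\Lambda u)+C'|u|^2$. Any $\lambda>C'$ will do.
\end{proof}

\begin{Lemma}
Let $\sigma\in C^\infty(M,\R)$. For $s\in\R$ there are formal series $a^s=\sum_{j\leq0}a^s_j$, with $a^s_j\in\Omega_j$, such that
\[a^sa^{-s}=1,\qquad (X+isH\sigma)a^s=0,\]
and $\sup|a^s_j|$ grows at most polynomially in $|j|$.
\label{lem:factor}
\end{Lemma}

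\begin{proof}
We may suppose that $\sigma$ has mean zero. By C. Liverani's theorem \cite{Li}, for $0<\alpha<1$ there is $\nu>0$ with
\begin{equation}
\Big|\int_{SM}(f\circ\phi_t)\,\psi\,d\mu\Big|\leq Ce^{-\nu|t|}\|f\|_{C^\alpha}\|\psi\|_{C^\alpha}
\label{eq:mixing}
\end{equation}
for all $f$ of mean zero, where $\mu$ is the Liouville measure. So $\Pi f:=\int_\R f\circ\phi_t\,dt$ is an invariant distribution. Guillarmou \cite[\S1]{Gu} proved that, on functions on $M$ of mean zero, $\Pi$ is injective and $f\mapsto(\Pi f)_0$ is the restriction of a self-adjoint elliptic pseudodifferential operator. The form $\langle\Pi f,f\rangle=\lim_{T\to\infty}T^{-1}|\int_0^Tf\circ\phi_t\,dt|^2$ is non-negative, so for functions on $M$ the equality $(\Pi f)_0=0$ implies $\Pi f=0$. By the Fredholm alternative there is $f\in C^\infty(M,\R)$ of mean zero such that $b:=\Pi f$ has $b_0=\sigma$. The distribution $b$ is real, and it is even in $v$ by time reversal. Its modes are smooth, since $\eta_+b_{j-1}+\eta_-b_{j+1}=0$.

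We claim that, uniformly in $x\in M$ and $\psi\in C^1(S_xM)$,
\begin{equation}
\Big|\int_{S_xM}(f\circ\phi_t)\,\psi\,dv\Big|\leq Ce^{-\nu|t|/4}\|\psi\|_{C^1}.
\label{eq:circles}
\end{equation}
By time reversal we may take $t\geq0$. The weak stable foliation is transverse to the fibres \cite{Kl} and of class $C^{1+\alpha}$ \cite{HK}. Sliding along its leaves gives, for a fixed small $\varepsilon_0$, a diffeomorphism $S:B(x,\varepsilon_0)\times S_xM\to\pi^{-1}B(x,\varepsilon_0)$ with uniform $C^{1+\alpha}$ bounds. It satisfies
\[d(\phi_tS(y,v),\phi_t(x,v))\leq C\,d(x,y)\qquad(t\geq0).\]
Let $\chi_\varepsilon$ be a standard bump function of integral one on $B(x,\varepsilon)$. The push-forward of $\chi_\varepsilon(y)\psi(v)\,dy\,dv$ by $S$ has a density with $C^\alpha$-norm at most $C\varepsilon^{-3}\|\psi\|_{C^1}$. By (\ref{eq:mixing}), the left hand side of (\ref{eq:circles}) is at most $C(\varepsilon+\varepsilon^{-3}e^{-\nu t})\|\psi\|_{C^1}$. The choice $\varepsilon=\varepsilon_0e^{-\nu t/4}$ proves the claim.

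For $0<r<1$, the function $b^r:=\sum r^{|j|}b_j$ is the convolution of $b$ along the fibres with the Poisson kernel. This kernel has $L^1$-norm one and $C^1$-norm $O((1-r)^{-2})$. Hence
\[\sup|b^r|\leq C\int_\R\min\{1,(1-r)^{-2}e^{-\nu|t|/4}\}\,dt\leq C+C\log\frac1{1-r}.\]
Put $\beta:=b_0+2\sum_{j<0}b_j$ and let $a^s$ be the formal series $e^{s\beta}$. Since $b$ is even and $Xb=0$, we have $X\beta=(\eta_+-\eta_-)\sigma=-iH\sigma$, which gives the equation for $a^s$. Finally $\mathrm{Re}\,\beta^r=b^r$, so
\[\Big|\sum_j r^{|j|}a^s_j\Big|=e^{sb^r}\leq C_s(1-r)^{-C|s|}.\]
Taking Fourier coefficients with $1-r=(2+|j|)^{-1}$ gives the growth bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Choose $\sigma$ so that $\mathrm{div}\,\mathrm{grad}\,\sigma-K$ is a constant $k_0$. By Gauss--Bonnet, $k_0>0$. For an integer $s>0$, give $E\otimes\kappa^s$ the Higgs field $\Phi$ and the connection $\nabla'$ obtained by adding the 1-form $isH\sigma$ to the tensor product of $\nabla$ and the Levi-Civita connection. Then
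\[i\star F_{\nabla'}=i\star F_\nabla+sk_0\,\Id.\]
Fix $s$ so large that Lemma \ref{lem:pestov} applies to the operator $P'$ of this pair. The section $\zeta^{-1}dz$ of $\pi^*\kappa$ is globally defined, has mode $-1$ and is parallel along $X$. By Lemma \ref{lem:factor}, $a^s$ is a distribution, and $u':=a^su\otimes(\zeta^{-1}dz)^s$ satisfies $P'u'=0$.

We locate the wave front set of $a^s$ as in \cite{BLP}. It lies in $\{\xi(V)\leq0\}$ because $a^s$ has no positive modes. By the transport equation it lies in $\{\xi(X)=0\}$ and is invariant under the lifted flow. Along this flow the derivative of $\xi(V)$ is $-\xi(H)$. So $\xi(V)$ changes sign at any non-zero covector with $\xi(X)=\xi(V)=0$, and the wave front set must lie in $\{\xi(V)<0\}$.

The same is then true for $u'$. In coordinates $(x,\theta)$ with $V=\partial_\theta$, the Fourier transform of $u'$, cut off in $x$, therefore decays rapidly on the half-space of non-negative modes. Hence $u^+:=\sum_{j\geq1}u'_j$ is smooth. As $(P'u^+)_j=(P'u')_j=0$ for $j\geq2$, Lemma \ref{lem:pestov} gives $u^+=0$. This means that $(a^su)_j=0$ for $j>s$, and for such $j$
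\[u_j=\sum_{p,q\leq0}a^{-s}_pa^s_q\,u_{j-p-q}=\sum_{p\leq0}a^{-s}_p(a^su)_{j-p}=0.\]
The double sum converges absolutely since the modes of $u$ decay rapidly. The same argument for the complex conjugate pair bounds the negative modes. For a framing $w$, apply the result to the columns of $w^{-1}=w^*$.
\end{proof}

\section{Framed pairs as lattices}

In this section and the next, $g$ is any metric on $M$. Let $\cA$ be the sheaf on $M$ of formal series $\sum_{j\geq0}a_j$, where $a_j$ is a smooth function of mode $j$. In a chart $\cA=C^\infty[[\zeta]]$. Let $\cA':=\cA[\zeta^{-1}]$. The geodesic equation reads $Xz=\zeta$, $X\zeta=-\rho^{-1}\rho_z\zeta^2$, and $\bar\zeta=(\rho\zeta)^{-1}$. So on $\cA'$ we have
\begin{equation}
D:=\rho\,\zeta X=\partial_{\bar z}+\rho\,\zeta^2\partial_z-\rho_z\,\zeta^3\partial_\zeta.
\label{eq:D}
\end{equation}
Under a change of chart $D$ transforms like $\partial_{\bar z}$.

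A {\it lattice} is a subsheaf $\cW\subset(\cA')^n$ that is locally of the form $\gamma\cA^n$ with $\gamma\in GL(n,\cA')$. We call $\gamma$ a local generator. By compactness $\zeta^N\cA^n\subset\cW\subset\zeta^{-N}\cA^n$ for some $N$. The lattice is {\it holomorphic} if $D\cW\subset\cW$.

In the next lemma $U\subset\C$ is open. The sheaf $R$ on $U$ is either $C^\infty[[t]]$, or the sheaf of germs along $t=0$ of holomorphic functions of $(z,t)\in U\times\C$. Subbundles are smooth in the first case and holomorphic in the second.

\begin{Lemma}
Let $\cW$ be a sheaf of $R$-modules with $t^NR^n\subset\cW\subset t^{-N}R^n$. Then $\cW$ is locally of the form $\gamma R^n$ with $\gamma\in GL(n,R[t^{-1}])$ if and only if $\cW/t^NR^n$ is the sheaf of sections of a subbundle of $t^{-N}R^n/t^NR^n$.
\label{lem:lattice}
\end{Lemma}

\begin{proof}
Suppose $\cW=\gamma R^n$. The orders in $t$ of $\det\gamma(x)$ and $\det\gamma^{-1}(x)$ are upper semicontinuous in $x\in U$ and add up to zero. So the first is locally a constant $m$. The bundle map $\gamma:R^n/t^{2N}R^n\to t^{-N}R^n/t^NR^n$ then has constant rank $nN-m$, and its image is a subbundle.

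Conversely, if $\cW/t^NR^n$ is a subbundle, so is $\cW/t^{N+1}R^n$. The fibre of the latter at a point $x$ is a quotient of a submodule of $t^{-N}\C[[t]]^n$, so it has $n$ generators over $\C[[t]]$. Extend them to local sections of $\cW$ and let $\gamma$ have these as columns. Their multiples by powers of $t$ span the nearby fibres, so $\cW=\gamma R^n+t^{N+1}R^n$ near $x$. In particular $\gamma b=t^N(\Id-tb')$ for some matrices $b,b'$ over $R$. Since $\Id-tb'$ is invertible, $\gamma$ is invertible over $R[t^{-1}]$ and $t^NR^n\subset\gamma R^n$. Thus $\cW=\gamma R^n$.
\end{proof}

\begin{Proposition}
The rule $\cW=w\cA^n$ is a bijection from the isomorphism classes of framed pairs with $w$ of finite degree onto the holomorphic lattices. It identifies $\cW/\zeta\cW$ with the sheaf of smooth sections of $E$, and $D$ induces $\nabla_{\partial_{\bar z}}$ on this quotient.
\label{prop:lattice}
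\end{Proposition}

\begin{proof}
If $w$ has finite degree, so does $w^{-1}=w^*$. Hence $\cW$ is a lattice, independent of the local frames of $E$. By (\ref{eq:framing}), $w^{-1}Dw=\rho\zeta(A+\Phi)$. This matrix has entries in $\cA$, and its constant term is $A(\partial_{\bar z})$. So $\cW$ is holomorphic and the last assertion holds.

Now let $\cW$ be a holomorphic lattice with local generator $\gamma$. Let $W_x$ be the space of trigonometric polynomials $S_xM\to\C^n$ that lie in $\gamma(x)\C[[\zeta]]^n$. Define $E_x$ to be the orthogonal complement of $\zeta W_x$ in $W_x$, for the normalized $L^2$-product on $S_xM$. Equivalently, $E$ is the orthogonal complement of $\zeta\cW/\zeta^{N+1}\cA^n$ in $\cW/\zeta^{N+1}\cA^n$, both regarded as subbundles of $\bigoplus_{|j|\leq N}\kappa^j\otimes\C^n$ by Lemma \ref{lem:lattice}. So $E$ is a smooth Hermitian bundle of rank $n$.

If $e,e'\in E_x$, then $\zeta^je\perp e'$ and $e\perp\zeta^je'$ for all $j\geq1$. So the pointwise inner product of $e$ and $e'$ is constant on $S_xM$. Therefore
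\[w(x,v)e:=e(v)\]
is a unitary trivialization of $\pi^*E$ of finite degree. In a local unitary frame of $E$ we have $w=\gamma b$, where $b$ has entries in $\cA$ and is invertible modulo $\zeta$. Hence $\cW=w\cA^n$.

Since $\cW$ is holomorphic, $w^{-1}Xw$ has no modes below $-1$. Being skew-Hermitian, it has none above $1$. So it equals $A+\Phi$, with $A$ a $\mathfrak u(n)$-valued 1-form and $\Phi$ a $\mathfrak u(n)$-valued function on the base. Under a change of frame these transform as a connection and an endomorphism, so we have a framed pair. The two constructions are inverse to each other: for a framed pair $W_x=w(x,\cdot)\C[\zeta]^n$, and the complement of $\zeta W_x$ in this space is $w(x,\cdot)\C^n$.
\end{proof}

\section{Straightening the geodesic vector field}

In a chart, let $Z\in\cA$ be a series with constant term $z$. For a smooth function $f$ on the chart define
\[f[Z]:=\sum_{j\geq0}\frac1{j!}(\partial_z^jf)(Z-z)^j\in\cA.\]
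The map $f\mapsto f[Z]$ is a homomorphism of algebras. If $Y=y_0\partial_{\bar z}+y_1\partial_z+y_2\partial_\zeta$ has coefficients in $\cA$, termwise differentiation gives the chain rule
\begin{equation}
Y(f[Z])=(\partial_zf)[Z]\,YZ+(\partial_{\bar z}f)[Z]\,y_0.
\label{eq:chain}
\end{equation}
A {\it formal map} is a homomorphism of sheaves $C^\infty_M\to\cA$ that has the form $f\mapsto f[Z]$ in each chart. We denote it by $Z$. The series that represents it in another chart $z'=\varphi(z)$ is $\varphi[Z]$.

\begin{Proposition}
Let $c>0$ be given by $c^2=\mathrm{Area}(M,g)/(\pi(\gen-1))$. There is a formal map with $Z=z+c\zeta+O(\zeta^2)$ and $DZ=0$.
\label{prop:endpoint}
\end{Proposition}

\begin{proof}
On $\cA$ we have $\eta_+=\zeta\partial_z-\rho^{-1}\rho_z\zeta^2\partial_\zeta$. For $b\in\Omega_{j-1}$ with $j\geq1$, the derivation $Y=b\,\eta_+$ is globally defined and raises modes by $j$. So $e^{Y}$ is an automorphism of $\cA$. By (\ref{eq:chain}), the series $f[e^{sY}Z]$ solves $\partial_s(\cdot)=Y(\cdot)$, and hence $e^Y(f[Z])=f[e^YZ]$. Thus $e^Y$ takes formal maps to formal maps.

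Start with the formal map
\[Z=e^{c\eta_+}z=z+c\zeta-\frac{c^2}2(\partial_z\log\rho)\zeta^2+O(\zeta^3).\]
Using (\ref{eq:D}) and $K=-2\rho^{-1}\partial_z\partial_{\bar z}\log\rho$ we find
\[DZ=\rho\Big(1+\frac{c^2K}4\Big)\zeta^2+O(\zeta^3).\]
Suppose inductively that a formal map satisfies $DZ=e\,\zeta^j+O(\zeta^{j+1})$ with $j\geq2$. By (\ref{eq:chain}), the coefficient $e'$ in the chart $z'=\varphi(z)$ satisfies $e'(\varphi_z)^{j-1}\overline{\varphi_z}=e$. So $e\,dz^{j-1}\otimes d\bar z$ is a global $(0,1)$-form with values in $\kappa^{j-1}$.

This form is $\bar\partial$-exact. For $j\geq3$ the reason is that $H^1(M,\kappa^{j-1})=0$. For $j=2$, its class in $H^1(M,\kappa)=\C$ is a multiple of
\[\int_M\Big(1+\frac{c^2K}4\Big)\,dA=\mathrm{Area}(M,g)-\pi c^2(\gen-1)=0.\]
Choose a global section $a\,dz^{j-1}$ with $\partial_{\bar z}a=-e$, and replace $Z$ by
\[\exp(a\zeta^{j-1}\eta_+)Z=Z+a\zeta^j+O(\zeta^{j+1}).\]
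The new formal map has $DZ=O(\zeta^{j+1})$. Each coefficient changes only finitely many times in this process, and the limit is the required map.
\end{proof}

\begin{Remark}{\rm If $K=-1$, then $c=2$. In the disc model one may take for $Z$ the expansion in $\zeta$ of the forward endpoint $(z+\sqrt\rho\,\zeta)/(1+\bar z\sqrt\rho\,\zeta)$ of the geodesic. The two endpoints identify the twistor space of the hyperbolic disc with a bidisc (cf. \cite{Mo}). Proposition \ref{prop:endpoint} provides formal endpoints for every metric.}
\end{Remark}

Fix $Z$ as in the proposition. Let $\iota$ be the automorphism of $\cA'$ induced by $v\mapsto-v$. It commutes with $D$. So $Z_+:=Z$ and $Z_-:=\iota Z$ are formal maps with $DZ_\pm=0$.

Let $p_1,p_2:M^2\to M$ be the projections. The sheaves $p_{1*}(\cO/\cO(-N\Delta))$ are holomorphic vector bundles on $M$. Let $\cB$ be the inverse limit of their sheaves of smooth sections. In a chart, with $t:=p_2^*z-p_1^*z$, we have $\cB=C^\infty[[t]]$, and the $\bar\partial$-operator acts on the coefficients. Taylor expansion in $t$ embeds the germs of $\cO(*\Delta)$ along $\Delta$ in $\cB':=\cB[t^{-1}]$.

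\begin{Theorem}
The formula
\[\Psi\Big(\sum_jb_jt^j\Big):=\sum_jb_j[Z_-]\,(Z_+-Z_-)^j\]
defines an isomorphism of sheaves of $\C$-algebras $\Psi:\cB'\to\cA'$ such that:
\begin{enumerate}
\item $\Psi(t^j\cB)=\zeta^j\cA$, and $\Psi$ induces the identity on $\cB/t\cB=C^\infty_M=\cA/\zeta\cA$;
\item $D\circ\Psi=\Psi\circ\partial_{\bar z}$;
\item $\Psi(f\circ\tau)=\iota\Psi(f)$ for every germ $f$ of $\cO(*\Delta)$ along $\Delta$.
\end{enumerate}
\label{thm:straight}
\end{Theorem}

\begin{proof}
In a chart $\Psi$ is a homomorphism with $\Psi(bt^j)=b\,(2c\zeta)^j+O(\zeta^{j+1})$. So it is bijective and (1) holds. For a holomorphic germ $f(z_1,z_2)$, Taylor's formula shows that $\Psi(f)$ is the formal substitution $f(Z_-,Z_+)$. This gives (3). It also shows that $\Psi(p_2^*\varphi)=\varphi[Z_+]$ for every local holomorphic function $\varphi$. This property and the rule $\Psi(b)=b[Z_-]$ for $b\in C^\infty_M$ determine $\Psi$ and do not involve the chart, so $\Psi$ is globally defined. Finally (2) follows from (\ref{eq:chain}) and $DZ_\pm=0$.
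\end{proof}

\section{Proofs of Theorems A and B}

\subsection{The framed correspondence}
Let $J_N$ be the holomorphic vector bundle $p_{1*}(\cO(N\Delta)^n/\cO(-N\Delta)^n)$ on $M$.

\begin{Theorem}
Let $g$ be any metric on $M$. The rule $\cW=\cA\cdot\Psi(\cF)$ is a $GL(n,\C)$-equivariant bijection from $\cL_n$ onto the holomorphic lattices. Hence $\cL_n$ parametrizes the framed pairs of finite degree, and all framed pairs if $g$ is Anosov. Moreover $(E,\nabla^{0,1})\cong\cF|_\Delta$.
\label{thm:framed}
\end{Theorem}

\begin{proof}
Fix $N$. By the holomorphic case of Lemma \ref{lem:lattice} and GAGA, the locally free sheaves satisfying (\ref{eq:sandwich}) correspond bijectively to the holomorphic subbundles of $J_N$ that are stable under multiplication by $t$. A smooth subbundle is holomorphic exactly when $\partial_{\bar z}$ preserves its sections. So, by the smooth case of the lemma, $\cF\mapsto\cB\cdot\cF$ is a bijection onto the sheaves between $t^N\cB^n$ and $t^{-N}\cB^n$ that are locally of the form $\gamma\cB^n$ and are preserved by $\partial_{\bar z}$. By Theorem \ref{thm:straight}, $\Psi$ carries these bijectively to the holomorphic lattices between $\zeta^N\cA^n$ and $\zeta^{-N}\cA^n$. Now apply Proposition \ref{prop:lattice} and Theorem \ref{thm:degree}.

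By parts (1) and (2) of Theorem \ref{thm:straight}, $\Psi$ induces a $C^\infty_M$-linear isomorphism from the smooth sections of $\cF|_\Delta$ to $\cW/\zeta\cW$ that intertwines $\partial_{\bar z}$ and $D$. This proves the last claim.
\end{proof}

In particular $\deg E=m(2\gen-2)$ when $\det\cF=\cO(-m\Delta)$.

\subsection{Proof of Theorem A}
By Lemma \ref{lem:livsic} and Theorem \ref{thm:framed}, the isomorphism classes of transparent pairs form the set $\cL_n/U(n)$.

A regular function on $M^2\setminus\Delta$ with a pole of order $j>0$ along $\Delta$ would give a non-zero holomorphic section of $\kappa^{-j}$. So these functions are constant. Given $(\cF,h)$, an orthonormal basis of $H^0(M^2\setminus\Delta,\cF)$ therefore trivializes $\cF$ off $\Delta$ and realizes it as an element of $\cL_n$. Every element of $\cL_n$ arises in this way, and two of them come from isomorphic couples exactly when they lie in one $U(n)$-orbit. \qed

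\subsection{Proof of Theorem B}
Let $\cF\in\cL_n$, with lattice $\cW$ and framed pair $(E,\nabla,\Phi,w)$. Let $q\in U(n)$ with $q^2=\Id$. We claim that the following are equivalent:
\begin{enumerate}
\item[(a)] the involution $e\mapsto q(e\circ\tau)$ preserves $\cF$ and acts trivially on $\cF|_\Delta$;
\item[(b)] the involution $q\iota$ preserves $\cW$ and acts trivially on $\cW/\zeta\cW$;
\item[(c)] $w(x,-v)=q\,w(x,v)$.
\end{enumerate}
By Theorem \ref{thm:straight}(3), $\Psi$ intertwines the two involutions. So the image of $\cF$ under the first has lattice $q\iota\cW$, and (a) is equivalent to (b) by Theorem \ref{thm:framed}. If (b) holds, then $q\iota$ is an isometry that preserves $W_x$ and $\zeta W_x$. It therefore preserves $E_x\cong W_x/\zeta W_x$ and fixes it pointwise, which is (c). If (c) holds, then $q\iota(wa)=w\,\iota(a)$ for $a\in\cA^n$, which gives (b).

Condition (c) makes $w^{-1}Xw$ odd in $v$, so it implies $\Phi=0$. Conversely, if $\Phi=0$ then $w(x,-v)$ is a second framing. By Lemma \ref{lem:livsic}, (c) then holds for a unique $q\in U(n)$, and necessarily $q^2=\Id$.

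Thus $(\cF,h)$ represents a connection exactly when $\tau$ lifts to an involution of $\cF$ that preserves $h$ and acts trivially on $\cF|_\Delta$, and this lift is then unique. The bundles $\varpi^*\cG$ in the theorem carry such a lift. Conversely, given the lift, averaging a local frame near a point of $\Delta$ produces an invariant local frame. So the invariant sections form a vector bundle $\cG$ on $\mathrm{Sym}^2M$ with $\varpi^*\cG=\cF$. These two operations are inverse to each other. \qed

\subsection{Examples}
The sheaf $\bigoplus_i\cO(-s_i\Delta)$ has lattice $\bigoplus_i\zeta^{s_i}\cA$. It gives the Levi-Civita connection on $\bigoplus_i\kappa^{s_i}$, one of the ghosts of \cite{P1}.

A holomorphic map $M\to\C\mathbb P^1$ is a holomorphic line subbundle $L\subset M\times\C^2$. By (\ref{eq:D}), the lattice $\zeta^{-1}\cA L+\zeta\cA^2$ is holomorphic, and it satisfies (b) with $q=-\Id$. The solution of (\ref{eq:pde}) equals $i$ on $L$ and $-i$ on $L^\perp$. These are the $SU(2)$-connections found in \cite{P1}.

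\begin{Remark}{\rm Theorem A needs some hypothesis on $g$. Suppose $M$ contains a round sphere with a small round disc $B$ removed. Let $f$ be a real function on this sphere, odd under the antipodal map and supported away from $\overline B\cup-\overline B$, and extend it by zero. It integrates to zero over each great circle, hence over each closed geodesic of $M$. The pairs $(d,if)$ form an infinite dimensional family of inequivalent transparent pairs of rank one, whereas $\cL_1\cong\Z$.}
\label{rem:cap}
\end{Remark}

\section{Proof of Theorem C and further consequences}

\subsection{The charge bounds the degree}
Let $\cF\in\cL(n,m,k)$. At the generic point of $\Delta$, a generator $\gamma$ of $\cF$ has elementary divisors $t^{s_1},\dots,t^{s_n}$, with $s_1\geq\dots\geq s_n$ and $\sum s_i=m$. We have
\begin{equation}
\cO(-s_1\Delta)^n\subset\cF\subset\cO(-s_n\Delta)^n,
\label{eq:type}
\end{equation}
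since this holds outside a finite set and the sheaves are locally free. Neither of these bundle maps vanishes identically on $\Delta$.

Given a full flag $C_1\subset\dots\subset C_n=\C^n$, set $\cF_i:=\cF\cap(\cO(*\Delta)\otimes C_i)$. The quotient $Q_i:=\cF_i/\cF_{i-1}$ is a coherent subsheaf of $\cO(*\Delta)$ that equals $\cO$ off $\Delta$. So $Q_i=I_{Y_i}(-d_i\Delta)$, where $I_{Y_i}$ is the ideal of a finite subscheme $Y_i$ supported on $\Delta$. Let $\ell_i$ be its length. Since $k=-\mathrm{ch}_2(\cF)$ and $\Delta^2=2-2\gen$,
\begin{equation}
k=\sum_i\ell_i+(\gen-1)\sum_id_i^2.
\label{eq:charge}
\end{equation}

\begin{Lemma}
$k\geq(\gen-1)\sum_is_i^2$.
\label{lem:charge}
\end{Lemma}

\begin{proof}
The sum $d_{i+1}+\dots+d_n$ is the least order along $\Delta$ of a maximal minor of $\gamma$ followed by the projection to $\C^n/C_i$. The least order of all minors of $\gamma$ of size $n-i$ is $s_{i+1}+\dots+s_n$. The two agree unless the Pl\"ucker vector of the projection lies in a certain proper linear subspace. So $d_i=s_i$ for a generic flag, and we apply (\ref{eq:charge}).
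\end{proof}

By the lemma and (\ref{eq:type}), one $N$ serves in (\ref{eq:sandwich}) for all of $\cL(n,m,k)$. The quotient bundle $p_{1*}(\cO(N\Delta)^n/\cF)$ of $J_N$ has rank $nN+m$. By Riemann--Roch on $M^2$, its degree is $k$ plus a constant depending only on $n,m,N,\gen$. So $\cL(n,m,k)$ is the subset of a Quot scheme of $J_N$ \cite{Gro} on which the quotient is locally free and the kernel is stable under $t$. The first condition is open and the second is closed. Hence $\cL(n,m,k)$ is a quasi-projective variety. Its classical topology is that of uniform, or equivalently $C^\infty$, convergence of holomorphic subbundles of $J_N$.

\subsection{The dimension}
Fix a flag. By (\ref{eq:charge}) there are finitely many possibilities for the numbers $d_i,\ell_i$. Stratify $\cL(n,m,k)$ so that these are constant and the sheaves $\cF_i,Q_i$ vary in flat families. We bound the dimension of a stratum by choosing the $Y_i$, and then $\cF_2,\dots,\cF_n$ in turn.

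The subschemes of length $\ell$ supported at one point of a smooth surface form a family of dimension $\ell-1$ \cite{Br}. So $Y_i$ moves in a family of dimension at most $\ell_i$. Given $\cF_{i-1}$ and $Q_i$, the sheaf $\cF_i/\cF_{i-1}$ is the graph of a homomorphism
\[Q_i\to(\cO(*\Delta)\otimes C_{i-1})/\cF_{i-1}.\]
The target has a filtration with quotients $T_j:=\cO(*\Delta)/Q_j$, $j<i$. We claim that
\begin{equation}
\dim\mathrm{Hom}(Q_i,T_j)\leq\ell_i+\ell_j+(\gen-1)(d_j-d_i)^2.
\label{eq:hom}
\end{equation}
After twisting we may suppose $d_i=0$. The sequence $0\to Q_i\to\cO\to\cO_{Y_i}\to0$ bounds the left hand side by
\[h^0(T_j)-\dim\mathrm{Hom}(\cO_{Y_i},T_j)+\dim\mathrm{Ext}^1(\cO_{Y_i},T_j).\]
All the groups $\mathrm{Ext}^p(\cO_{Y_i},\cO(*\Delta))$ vanish, because $t$ is nilpotent on the first sheaf and invertible on the second. Hence $\mathrm{Ext}^p(\cO_{Y_i},T_j)=\mathrm{Ext}^{p+1}(\cO_{Y_i},Q_j)$. Also $\mathrm{Hom}(\cO_{Y_i},Q_j)=0$, so the last two terms add up to $\chi(\cO_{Y_i},Q_j)=\ell_i$. The sheaf $T_j$ is filtered by $\cO_{Y_j}$ and the line bundles $\kappa^a$ on $\Delta$ with $a<d_j$. We have $h^0(\kappa^a)=0$ for $a<0$ and $h^0(\kappa^a)\leq(2a+1)(\gen-1)$ for $a\geq0$. So $h^0(T_j)\leq\ell_j+(\gen-1)d_j^2$, and (\ref{eq:hom}) follows.

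Adding up and using (\ref{eq:charge}), the dimension is at most
\[n\sum_i\ell_i+(\gen-1)\sum_{j<i}(d_j-d_i)^2=nk-m^2(\gen-1).\]

For the lower bound let $n\geq2$ and $\cF^0:=\cO(-(m-1)\Delta)\oplus\cO^{n-1}$. Let $L$ be a line bundle on $\Delta$ of large degree $d$. The bundle $\mathrm{Hom}(\cF^0|_\Delta,L)$ is globally generated and has rank at least two, so its generic section vanishes nowhere. Up to scalars, the surjections $\cF^0\to L$ thus form a variety of dimension $nd+O(1)$. Their kernels are distinct elements of $\cL(n,m,k)$, where $k-d$ does not depend on $d$. Hence $\dim\cL(n,m,k)\geq nk-O(1)$ for all large $k$.

\subsection{The topology}
Fix $m$ and $N$. If the subbundles in Lemma \ref{lem:lattice} converge in $C^\infty$, then local generators can be chosen to converge coefficientwise in $C^\infty$: project a generator of the limit onto them, modulo $t^{N+1}$. Conversely, convergent generators give convergent subbundles, since the rank $nN-m$ is fixed. Each coefficient of $\Psi^{\pm1}(b)$ is obtained by applying differential operators to finitely many coefficients of $b$. Hence a sequence $\cF_\nu$ converges, as subbundles of $J_N$, if and only if the subbundles $\cW_\nu/\zeta^N\cA^n$ converge in $C^\infty$.

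Suppose $\cF_\nu\to\cF$. Then the bundles $E_\nu\subset\bigoplus_{|j|\leq N}\kappa^j\otimes\C^n$ of Proposition \ref{prop:lattice} converge in $C^\infty$. Identify them with their limit by the unitary part of the orthogonal projection. The framings then converge, and by (\ref{eq:framing}) so do the pairs.

Conversely, let transparent pairs on $E$ converge in $C^\infty$, and choose framings $w_\nu$. By Theorem \ref{thm:degree} their degrees have a common bound $N$. A column $u$ of $w_\nu^{-1}$ has unit length and satisfies
\[\eta_+u_{j-1}=-\Phi u_j-\eta_-u_{j+1}\]
for the operators of the $\nu$-th pair. Elliptic estimates and descending induction from $j=N+1$ bound all derivatives of $u$ uniformly in $\nu$. So every subsequence of $w_\nu$ has a further subsequence that converges in $C^\infty$ to a framing of the limit pair. Along it the subbundles of $J_N$ converge. Their degrees, and hence the charges, are eventually constant. The bijection of Theorem A is therefore continuous in both directions, and Theorem C is proved. \qed

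\subsection{Uniqueness for the trivial connection}

\begin{Corollary}
Let $(E,\nabla,\Phi)$ be a transparent pair on an Anosov surface. If $(E,\nabla^{0,1})$ is semistable, then $\Phi=0$ and $(E,\nabla)$ is isomorphic to $\kappa^s\otimes\C^n$ with the Levi-Civita connection, for some $s\in\Z$. If $\deg E=0$ and the largest eigenvalue $\lambda_{\max}$ of $i\star F_\nabla$ satisfies
\[\int_M\lambda_{\max}\,dA<4\pi(\gen-1),\]
then the pair is trivial.
\label{cor:unique}
\end{Corollary}

\begin{proof}
Restricting (\ref{eq:type}) to $\Delta$ gives a non-zero holomorphic map $\kappa^{s_1}\to E$. So $E$ has a holomorphic line subbundle $L$ of degree at least $s_1(2\gen-2)$. Semistability gives $s_1\leq m/n$. Under the second hypothesis $m=0$, and since curvature decreases in holomorphic subbundles, $2\pi\deg L\leq\int_M\lambda_{\max}\,dA$. This gives $s_1\leq0$. In both cases all the $s_i$ are equal, and $\cF=\cO(-s_1\Delta)^n$ by (\ref{eq:type}).
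\end{proof}

The hypothesis of \cite[Theorem A]{P1} gives $\lambda_{\max}<-K$, which implies ours. When $K<0$, the bundle $\kappa\oplus\kappa^{-1}$ shows that the constant is sharp.

\subsection{Other structure groups}
\label{sub:groups}
Let $G\subset U(n)$ be a closed connected subgroup with complexification $G_\C$. A $G$-pair is a pair with an atlas of unitary frames, related by $G$-valued transition functions, in which $A$ and $\Phi$ take values in the Lie algebra of $G$. Let $\cL_G\subset\cL_n$ consist of those $\cF$ for which $\gamma(x)\C[[t]]^n$ lies in the orbit $G_\C(\C((t)))\cdot\C[[t]]^n$ for every $x\in M$, where $\gamma$ is a local generator. This orbit is the affine Grassmannian of $G_\C$. So $\cL_G$ is the set of holomorphic sections of the Beilinson--Drinfeld Grassmannian of $G_\C$ over $M$ (see \cite{Zh}).

\begin{Corollary}
If $g$ is Anosov, the isomorphism classes of transparent $G$-pairs are in 1-1 correspondence with $\cL_G/G$.
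\end{Corollary}

\begin{proof}
A framing of a $G$-pair that lies in $G$ at a point with dense orbit is $G$-valued everywhere. So $G$-valued framings exist, and they are unique up to $G$. Such a framing determines the $G$-structure, and all fibres of its lattice lie in the orbit above, with $\zeta$ in place of $t$.

Conversely, every element of that orbit is generated by a polynomial loop in $G$ (\cite[\S8.6]{PS}, \cite[\S1.6]{Zh}). Unitary generators are unique up to right multiplication by $U(n)$. So if all fibres of a lattice lie in the orbit, its unitary generator $w$ becomes $G$-valued once it is normalized to be $\Id$ along a local section of $SM$. For a holomorphic lattice this defines a framed $G$-pair.

The argument also shows that all fibres lie in the orbit if and only if there are local generators in $G_\C(\cA')$. The same is true over $\cB'$, using the circles $|t|=1$. This last condition is preserved by $\Psi$, which is an isomorphism of $\C$-algebras.
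\end{proof}

Finally we drop unitarity. A {\it framed complex pair} consists of any connection and endomorphism on a complex bundle, together with a smooth invertible solution $w$ of (\ref{eq:framing}). Call a smooth $GL(n,\C)$-valued function $b$ {\it positive} if $b$ and $b^{-1}$ have no negative modes. The reduction below to the unitary case by factorization is borrowed from \cite{PSa}.

\begin{Corollary}
If $g$ is Anosov, the isomorphism classes of framed complex pairs of rank $n$ correspond bijectively to the couples $(\cF,\cF')\in\cL_n\times\cL_n$ whose unitary framings $w_1,w_2$ satisfy the following open condition: on each fibre of $SM$, $w_1^{-1}\bar w_2=b_1\bar b_2^{-1}$ for some positive loops $b_1,b_2$.
\end{Corollary}

\begin{proof}
By \cite[Theorem 8.1.1]{PS}, locally over $M$ we can write $w=w_1b_1$ and $\bar w=w_2b_2$, with $w_i$ unitary and $b_i$ positive. The factors are smooth, and $w_i$ is unique up to right multiplication by a $U(n)$-valued function on the base. The skew-Hermitian function
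\[w_1^{-1}Xw_1=b_1(A+\Phi)b_1^{-1}-(Xb_1)b_1^{-1}\]
has no modes below $-1$. So the local functions $w_1$ glue to a framed unitary pair, and likewise the $w_2$. Theorem \ref{thm:framed} gives $\cF$ and $\cF'$, and the condition holds.

Conversely, assume the condition. By \cite[Theorem 8.1.2]{PS}, $b_1$ and $b_2$ can be chosen smoothly, locally over $M$. The function $w:=w_1b_1=\bar w_2\bar b_2$ is unique up to right multiplication by a $GL(n,\C)$-valued function on the base. Its two expressions show that $w^{-1}Xw$ has no modes below $-1$ and none above $1$. So $w$ defines a framed complex pair, and the two constructions are inverse to each other.
\end{proof}

Unlike the data in Theorems A and B, this open condition involves the metric.

\end{document}
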